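\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathsf b}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Teichm\"uller TQFT and renormalized volume]{The volume conjecture in Teichm\"uller TQFT for\\ convex cocompact hyperbolic 3-manifolds}
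\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a volume conjecture in Teichm\"uller TQFT, including the 1-loop term, for every orientable convex cocompact hyperbolic 3-manifold of infinite volume with non-elementary fundamental group. A conformal structure on the boundary is encoded by the angles of a Delaunay triangulation of mesh $\delta$. We take the Kashaev--Luo--Vartanov partition function with these boundary angles and normalize it by that of the Fuchsian manifold. Its semi-classical exponent is the renormalized volume, up to $O(\delta^2)$. After a first order quantum correction of the boundary angles, which does not depend on the 3-manifold, its 1-loop term is the square root of the normalized adjoint Reidemeister torsion, up to $O(\delta)$. No symmetry or periodicity of the triangulations is assumed.
\end{abstract}

\maketitle
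\tableofcontents

\section{Introduction}

The volume conjecture of Andersen and Kashaev \cite{AK} predicts that the state integrals of Teichm\"uller TQFT decay at a rate given by hyperbolic volume. Ben Aribi--Wong \cite{BAW} and Wong \cite{W1} prove it, and identify the 1-loop term, for knot complements with a FAMED geometric or a generalized FAMED semi-geometric triangulation. These hypotheses are studied further in \cite{Kam,Ha}, and Ge \cite{Ge} shows that every cusped hyperbolic 3-manifold has a geometric triangulation. For state integrals of Turaev--Viro type and their relation with torsion, see \cite{LMSWY,W2,MW}.

All of these results concern manifolds of finite volume. The interpretation of the theory as three-dimensional quantum gravity makes its main prediction in infinite volume. For a convex cocompact manifold with conformal boundary $X$, the squared norm of the partition function should behave like
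\[
\exp\left(-V_R(X)/\pi\B^2\right)
\]
as $\B\to0$, where $V_R$ is the renormalized volume. A 1-loop determinant should appear at the next order. See Collier--Eberhardt--Zhang \cite{CEZ}. The difficulty is that a state integral accepts a triangulated boundary with angles, and not a conformal structure. One has to pass to a continuum limit, in which the number of integration variables and the volume both tend to infinity.

In this paper we control this limit for the first two terms of the semi-classical expansion. The result holds for all convex cocompact manifolds, with compressible or incompressible boundary, and at every point of Teichm\"uller space.

\subsection{Boundary conditions and partition functions}\label{sub:bc}

Throughout, $\Sigma$ is a non-empty closed oriented surface whose components have genus at least two. A \emph{filling} of $\Sigma$ is a compact connected oriented 3-manifold $M$ with $\partial M=\Sigma$ whose interior has a convex cocompact hyperbolic metric. By Ahlfors--Bers theory, each $X\in\Teich(\Sigma)$ is the conformal boundary of a unique such structure $M_X$. We give $X$ its hyperbolic metric.

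Let $\T$ be a geodesic triangulation of $X$, with vertex set $P$ and edge set $E$. If an edge $e$ of a triangle has opposite angle $\alpha$ and adjacent angles $\alpha',\alpha''$, put $\psi=(\pi+\alpha-\alpha'-\alpha'')/2$. Let $\theta_e$ be the sum of the two numbers $\psi$ at $e$. The triangulation is strictly Delaunay exactly when all $\theta_e<\pi$.

\begin{definition}\label{def:mesh}
We call $\T$ an \emph{$(\eta,\delta)$-mesh} if it is strictly Delaunay, its edge lengths lie in $[\eta\delta,\delta]$, and its angles are at least $\eta$.
\end{definition}

Every $X$ has a $(1/4,\delta)$-mesh for all small $\delta$. Indeed, take the Delaunay triangulation of a small generic perturbation of a maximal $\delta/3$-separated set. We write
\[
\R^E_0=\Big\{\vartheta\in\R^E\ \Big|\ \sum_{e\ni p}\vartheta_e=0\text{ for all }p\in P\Big\}.
\]

An \emph{ideal triangulation} $Y$ of $(M,\T)$ is a triangulation of $M$, with self-gluings allowed, which restricts to $\T$ on $\Sigma$ and has no further vertices. A \emph{quad} $q$ is a pair of opposite edges of a tetrahedron. The orientation orders the three quads $q,q',q''$ of a tetrahedron cyclically. An \emph{angle structure with boundary angles $\theta$} assigns a number $\alpha_q>0$ to each quad, with sum $\pi$ in each tetrahedron, sum $2\pi$ at each interior edge, and sum $\theta_e$ at each $e\in E$.

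Let $E^\circ$ be the set of interior edges. For a function $s$ on the edges of $Y$, let $\tilde s_q$ be the sum of its values on the two edges of $q$, and put $y_q(s)=\tilde s_{q'}-\tilde s_{q''}$. We use the Turaev--Viro form of Teichm\"uller TQFT, due to Kashaev, Luo and Vartanov \cite{KLV}, with zero boundary state:
\begin{equation}\label{defZ}
\mathcal Z_\B(Y,\theta)=\int_{\R^{E^\circ}}\prod_q S_\B\Big(\frac{Q\alpha_q}{\pi}+iy_q(s)\Big)\,ds,\qquad Q=\B+\B^{-1}.
\end{equation}
Here $\B>0$, the function $s$ is extended by zero to $E$, and $S_\B$ is the double sine function. The integral is real and depends on $\alpha$ only through $\theta$ (Lemma \ref{lem:conv}). It plays the role of the squared norm of the Andersen--Kashaev partition function; see \cite{KLV,W2}.

\subsection{Asymptotics in infinite volume}

By an \emph{ideal polyhedral structure} on $(M,\T)$ we mean a closed convex subset $N$ of some $M_{X'}$ with the following properties. It is homeomorphic to $M\smallsetminus P$ and contains a neighborhood of the convex core. Its boundary consists of ideal triangles glued according to $\T$, with dihedral angles less than $\pi$. A \emph{geometric triangulation} of $N$ is an ideal triangulation of $(M,\T)$ by non-degenerate geodesic ideal tetrahedra of $N$.

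The basic example lies in the Fuchsian manifold $X\times\R$. The ideal prisms over the triangles of a mesh form an ideal polyhedral structure $N_F$ on $\Sigma\times I$, with dihedral angles $\theta$ on both copies of $\Sigma$ (compare \cite{Le}).

The renormalized volume $V_R(M,X)$ and the normalized adjoint torsion $\Tor(M,X)>0$ are recalled in Sections \ref{sub:VR} and \ref{sub:tor}. Our main result is the following.

\begin{theorem}\label{main}
Fix $X\in\Teich(\Sigma)$ and $\eta>0$. To every $(\eta,\delta)$-mesh $\T$ of $X$ with $\delta$ small, one can associate a vector $\vartheta\in\R^E_0$, with entries bounded independently of $\T$, which has the following property.

For every filling $M$ of $\Sigma$ there are constants $\delta_0,C>0$, depending only on $M,X,\eta$, such that the following statements hold when $\delta<\delta_0$.
\begin{enumerate}
\item There is an ideal polyhedral structure $N$ on $(M,\T)$ with dihedral angles $\theta$. Both $N$ and $N_F$ have geometric triangulations.
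\item For any geometric triangulations $Y$ of $N$ and $Y_F$ of $N_F$,
\[
\frac{\mathcal Z_\B(Y,\theta+\B^2\vartheta)}{\sqrt{\mathcal Z_\B(Y_F,\theta+\B^2\vartheta)}}
=\mathcal A\,\exp\Big(-\frac{\mathcal V}{\pi\B^2}\Big)\big(1+o_{\B\to0^+}(1)\big),
\]
where $\mathcal V$ and $\mathcal A$ do not depend on $Y$ and $Y_F$.
\item We have
\[
|\mathcal V-V_R(M,X)|\le C\delta^2\qquad\text{and}\qquad
\big|\mathcal A-\sqrt{\Tor(M,X)}\big|\le C\delta .
\]
\end{enumerate}
\end{theorem}

The boundary condition $\theta+\B^2\vartheta$ is computed on the surface alone, and the same boundary condition works for all fillings. The vector $\vartheta$ is the variation of $\theta$ under an infinitesimal change of $X$. Thus, at this order, all the lattice effects amount to a shift of the conformal structure by $O(\B^2)$. The shift does not affect the exponent.

\begin{corollary}\label{cor}
Let $\T_k$ be $(\eta,\delta_k)$-meshes of $X$ with $\delta_k\to0$ and with angles $\theta_k$. Let $Y_k$ and $Y_{F,k}$ be geometric triangulations as in Theorem \ref{main}. Then
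\[
\lim_{k\to\infty}\ \lim_{\B\to0^+}\ \pi\B^2\log\frac{\mathcal Z_\B(Y_k,\theta_k)}{\sqrt{\mathcal Z_\B(Y_{F,k},\theta_k)}}=-V_R(M,X).
\]
\end{corollary}

The proof starts from an exact formula for the leading term at a fixed boundary triangulation. Let $N$ be an ideal polyhedral structure. Choose a horoball $h_p$ at each vertex, and let $\ell_e$ be the signed length of the edge $e$ between its two horoballs. The holonomy and the horoballs, up to isometry, vary in a manifold of dimension $|E|$. This manifold carries the density $\tau_M\prod_p dh_p$, where $\tau_M$ is the torsion density and $dh$ is the invariant density on horoballs, normalized as in Section \ref{sub:horo}.

\begin{theorem}\label{fixed}
Every ideal polyhedral structure $N$ on $(M,\T)$ has a geometric triangulation. Let $Y$ be any such triangulation, let $\theta$ be the dihedral angles of $N$, and let $\vartheta\in\R^E_0$. Then
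\[
\mathcal Z_\B(Y,\theta+\B^2\vartheta)=A(N)\exp\Big(-\frac{\Vol(N)}{\pi\B^2}+\frac1{2\pi}\sum_{e\in E}\vartheta_e\ell_e\Big)\big(1+o_{\B\to0^+}(1)\big).
\]
The boundary lengths $(\ell_e)_{e\in E}$ are local coordinates on the manifold above, and $A(N)>0$ is given by
\begin{equation}\label{amp}
A(N)^2=\exp\Big(\sum_{e\in E}\Big(\frac{\theta_e}{\pi}-1\Big)\ell_e\Big)\ \frac{\tau_M\prod_{p\in P}dh_p}{\prod_{e\in E}d\ell_e}.
\end{equation}
\end{theorem}

We describe the main ideas. Formula \eqref{amp} eliminates the interior of the triangulation, over which we have no quantitative control as $\delta\to0$. What remains is the determinant of an operator on the surface, of size about $\delta^{-2}$. A discrete Korn inequality shows that this operator has a uniformly bounded inverse (Proposition \ref{prop:inv}). Passing from $N_F$ to $N$ changes each row by $O(\delta^2)$ in the mean square, through the Schwarzian derivative at infinity. The perturbation therefore has Hilbert--Schmidt norm $O(\delta)$, and only a term linear in the Schwarzian survives in the limit (Proposition \ref{prop:loop}). Finally, an identity valid for triangles of every shape shows that any such linear term can be cancelled by moving $X$ (Lemma \ref{lem:pair}).

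\begin{remark}
Several ingredients have earlier sources. The use of the volume of angle structures goes back to Casson and Rivin \cite{Ri}. Polyhedral structures with prescribed dihedral angles are constructed by Schlenker \cite{Sch}; we need a quantitative existence statement, which we prove directly. The relation between the Faddeev--Volkov model and circle patterns is due to Bazhanov, Mangazeev and Sergeev \cite{BMS}. Jacobians of Delaunay angles, and their behavior near isoradial triangulations, are studied by David--Eynard \cite{DE} and David--Scott \cite{DS}. The idea of reading the Jacobian of cone angles with respect to lengths as a torsion comes from the Ponzano--Regge model \cite{Ko,BNG}. For cusped manifolds, see \cite{MW}.
\end{remark}

\begin{remark}
Suppose that $M$ is a handlebody. The holomorphic factorization formula of McIntyre and Takhtajan \cite{MT} suggests writing $\sqrt{\Tor(M,X)}$, up to a factor depending only on $X$, as
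\[
e^{-13V_R/6\pi}\prod_{\gamma}\prod_{m\ge2}|1-q_\gamma^m|^{-1},
\]
where $\gamma$ runs over primitive conjugacy classes, with multipliers $q_\gamma$. In this form Theorem \ref{main} exhibits the 1-loop determinant of \cite{GMY} and the first two terms of the central charge $1+6Q^2=6\B^{-2}+13+6\B^2$. We have not rederived this factorization in our normalization, and we do not use it.
\end{remark}

\begin{remark}
The limit $\B\to0$ is taken before the limit $\delta\to0$. We do not construct a continuum limit at fixed $\B$, and we do not identify \eqref{defZ} with the conformal block amplitudes of \cite{CEZ}. Independence of the geometric triangulation is proved for the two coefficients $\mathcal V$ and $\mathcal A$ only.
\end{remark}

\section{Preliminaries}

\subsection{Angle structures}

Let $Y$ be an ideal triangulation of $(M,\T)$ with $n$ tetrahedra. Let $\mathcal S$ be the $2n$-dimensional space of functions on quads with sum zero in each tetrahedron. For $a\in\mathcal S$, let $\omega_e(a)$ be the sum of $a$ around the edge $e$.

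\begin{lemma}\label{lem:lin}
The map $y:\R^{E^\circ}\to\mathcal S$ is injective, and its image is $\ker\omega$. The image of $\omega$ consists of the functions on $E\cup E^\circ$ whose sum at every vertex is zero.
\end{lemma}

\begin{proof}
Let $s$ be any function on the edges. In one tetrahedron, $\tilde s$ is constant exactly when $s_{ij}=u_i+u_j$ for some numbers $u_i$ at the corners. These numbers are determined by any face containing the corner, and the vertex links are connected. Hence $y(s)=0$ if and only if $s_{ij}=u_i+u_j$ for a function $u$ on $P$. If $s$ vanishes on $E$, then $u=0$, which proves injectivity.

The same functions $s$ form the kernel of the adjoint of $\omega$. This gives the image of $\omega$, and it shows that $\dim\ker\omega=2n-|E^\circ|-|E|+|P|$. The vertex links are discs, so adding their Euler characteristics gives $|P|=2|E^\circ|+|E|-2n$. Thus $\dim\ker\omega=|E^\circ|$. Finally, $\omega(y(s))=0$ for $s\in\R^{E^\circ}$, because the contributions of consecutive tetrahedra around an interior edge cancel across their common face, as in \cite{NZ}.
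\end{proof}

\subsection{The double sine function}

For $0<\re z<Q$,
\[
\log S_\B(z)=\int_0^\infty\Big(\frac{\sinh((Q-2z)t)}{2\sinh(\B t)\sinh(t/\B)}-\frac{Q-2z}{2t}\Big)\frac{dt}t .
\]
For fixed $\B$ one has the standard estimate
\begin{equation}\label{Sinfty}
\log|S_\B(z)|=-\pi\big(Q/2-\re z\big)|\im z|+O(1)
\end{equation}
on closed substrips. Let $\Lambda(\zeta)=-\int_0^\zeta\log(2\sin t)\,dt$ be the Lobachevsky function, extended holomorphically to $0<\re\zeta<\pi$.

\begin{lemma}\label{lem:S}
Uniformly on closed substrips of $0<\re\zeta<\pi$,
\[
\log S_\B\Big(\frac{\zeta}{\pi\B}+\frac\B2\Big)=-\frac{\Lambda(\zeta)}{\pi\B^2}+O\big(\B^2(1+|\im\zeta|)\big).
\]
\end{lemma}

\begin{proof}
Put $k=1-2\zeta/\pi$ and $t=\B u$. If we replace $\sinh(\B^2u)$ by $\B^2u$, the integral becomes $\B^{-2}$ times
\[
\int_0^\infty\Big(\frac{\sinh ku}{\sinh u}-k\Big)\frac{du}{2u^2}.
\]
This function has second derivative $\cot\zeta/\pi$ and vanishes at $\zeta=0$ and $\zeta=\pi/2$, so it equals $-\Lambda(\zeta)/\pi$. Since $|1/\sinh x-1/x|\le x/6$ for $x>0$, the error is at most $\frac{\B^2}{12}\int_0^\infty|\sinh ku|/\sinh u\,du$. This has the required size.
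\end{proof}

\subsection{Horoballs}\label{sub:horo}

Let $G=\mathrm{PSL}_2(\C)$, with Lie algebra $\g$ regarded as a real vector space. We identify the space $\mathcal H$ of horoballs with the future light cone in $\R^{3,1}$. The rescaling $h\mapsto e^uh$ adds $u$ to all distances from $h$, and it multiplies the invariant density $dh$ by $e^{2u}$.

For an ideal tetrahedron with horoballs, the numbers $a_q=\exp(\tilde\ell_q/2)$ are the sides of a Euclidean triangle whose opposite angles are the dihedral angles $\alpha_q$. If $R$ is its circumradius, then
\begin{equation}\label{sines}
a_q=2R\sin\alpha_q,\qquad
d\alpha_q=\cot\alpha_{q'}\,d\log\frac{a_q}{a_{q''}}+\cot\alpha_{q''}\,d\log\frac{a_q}{a_{q'}} .
\end{equation}

An ideal edge, triangle or oriented tetrahedron $\sigma$ with horoballs is determined up to $G$ by its edge lengths. Define $k_\sigma$ by
\begin{equation}\label{defk}
\prod_{p\in\sigma}dh_p=k_\sigma\,dg\prod_{e\subset\sigma}d\ell_e .
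\end{equation}
Here $dg$ is a Haar density. When $\sigma$ is an edge, $dg$ is divided by the angle measure on the rotations about $\sigma$.

\begin{lemma}\label{lem:k}
The densities $dh$ and $dg$ can be normalized so that, for an edge, a triangle and a tetrahedron respectively,
\[
k_{12}=e^{2\ell_{12}},\qquad k_{123}=e^{\ell_{12}+\ell_{13}+\ell_{23}},\qquad k_{1234}=a_qa_{q'}a_{q''}R .
\]
\end{lemma}

\begin{proof}
By rescaling the horoballs, the first two formulas hold up to constants. The normalizations of $dh$ and $dg$ make both constants equal to one.

Now fix $h_1,h_2,h_3$, and let $q$ be the quad containing the edge $12$. Then
\[
dh_4=(k_{124}/k_{12})\,d\alpha_q\,d\ell_{14}\,d\ell_{24}.
\]
By \eqref{sines}, $\partial\alpha_q/\partial\ell_{34}=\frac12(\cot\alpha_{q'}+\cot\alpha_{q''})=a_qR/(a_{q'}a_{q''})$. Since $k_{123}k_{124}/k_{12}=(a_{q'}a_{q''})^2$, the third formula follows.
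\end{proof}

\subsection{Renormalized volume}\label{sub:VR}

We follow \cite{KS}. Let $\Sigma$ carry a complex projective structure, and let $g=\varrho^2|dz|^2$ be the hyperbolic metric in its conformal class, written in a projective chart. The metric assigns to a point $p$ the horoball at $p$ of Euclidean diameter $2/\varrho(p)$. The envelope of the horospheres of $e^{2r}g$ is the \emph{Epstein surface} $S_r$. For $r_0$ large, the surfaces $S_r$ with $r\ge r_0$ are equidistant and foliate a hyperbolic end $\Sigma\times[r_0,\infty)$.

The induced metric and the shape operator of $S_r$ have the form
\begin{equation}\label{epstein}
\mathrm I=c_r\,g(D\cdot,D\cdot),\qquad B=2D^{-1}-\mathrm{Id}.
\end{equation}
Here $c_r$ is a constant and $D$ is a $g$-self-adjoint operator whose trace depends only on $r$ and the curvature of $g$.

For the projective structure at infinity of $M_X$, the surface $S_r$ bounds a compact region $N_r$. With $H=\tr B$, the renormalized volume is
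\[
V_R(M,X)=\Vol(N_r)-\frac14\int_{S_r}H\,da+\pi r\chi(\Sigma).
\]
It is independent of $r$, is smooth in $X$, and vanishes for Fuchsian manifolds.

We use the Schl\"afli formula for a smooth family of hyperbolic manifolds with boundary \cite{Mi2,RS,So}. A smooth boundary component contributes $\frac12\int(\dot H+\frac12\langle\dot{\mathrm I},\mathrm{II}\rangle)\,da$ to the derivative of the volume. An ideal polyhedral component contributes $-\frac12\sum_e\ell_e\dot\theta_e$.

\begin{lemma}\label{lem:W}
Let the projective structure vary with $g$ and $r$ fixed. Then
\[
\frac12\int_{S_r}\Big(\dot H+\frac12\langle\dot{\mathrm I},\mathrm{II}\rangle\Big)da=\frac14\,\frac{d}{dt}\int_{S_r}H\,da .
\]
\end{lemma}

\begin{proof}
This is a special case of the variation formula in \cite{KS}. The difference of the two sides is $\frac14\int(\dot H+\langle\dot{\mathrm I},\mathrm{II}-\frac H2\mathrm I\rangle)\,da$. By \eqref{epstein} and the Cayley--Hamilton identity, the integrand is
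\[
2\tr(D^{-2}\dot D)-2\tr(D^{-1})\tr(D^{-1}\dot D)=-2\det(D)^{-1}\tr\dot D=0.\qedhere
\]
\end{proof}

\subsection{Adjoint torsion}\label{sub:tor}

Let $\pi_1(M)$ act on $\g$ through the holonomy of $M_X$. Then $H^0(M;\g)=0$, and $H^1(M;\g)$ is identified with $T_X\Teich(\Sigma)$; see \cite[Chapter 8]{Kap}. Its dimension is $-6\chi(M)$, so $H^2(M;\g)=0$.

The Haar density on $\g$ gives densities on the cellular cochain groups of a 2-dimensional spine of $M$. Dividing the density on $C^1$ by those on $C^0$ and $C^2$ gives a density $\tau_M$ on $H^1(M;\g)$. This is the Reidemeister torsion, and it does not depend on the spine \cite{Mi1}. At the Fuchsian structure on $\Sigma\times I$ we similarly get a density $\tau_{\Sigma\times I}$ on $T_X\Teich(\Sigma)\oplus T_X\Teich(\Sigma)$. For a basis $\mathbf e$ of $T_X\Teich(\Sigma)$, put
\[
\Tor(M,X)=\frac{\tau_M(\mathbf e)}{\sqrt{\tau_{\Sigma\times I}(\mathbf e\oplus\mathbf e)}} .
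\]
This does not depend on $\mathbf e$. Since $\chi(\Sigma)=2\chi(M)$, it does not depend on the Haar density either.

\section{Computation of the partition functions}

In this section $N$ is a fixed ideal polyhedral structure on $(M,\T)$, with holonomy group $\Gamma$.

\subsection{Existence of geometric triangulations}

\begin{proposition}\label{prop:EP}
$N$ has a geometric triangulation.
\end{proposition}

\begin{proof}
We adapt the construction of Epstein and Penner \cite{EP}. The lift $\tilde N\subset\HH^3$ is the closed convex hull of its ideal vertices, which lie in the domain of discontinuity. Let $\mathcal B\subset\mathcal H$ be a $\Gamma$-invariant choice of horoballs at these vertices. The set $\mathcal B$ is discrete in $\R^{3,1}$, and its directions accumulate only at the limit set. We make two observations about a linear functional $\lambda$ on $\R^{3,1}$ and a limit point $\xi$.

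(a) \emph{If $\lambda\ne0$, $\lambda\ge0$ on $\mathcal B$ and $\lambda(\xi)=0$, then $\lambda$ vanishes at no other point of the sphere.} Otherwise $\lambda$ defines a half-space containing $\tilde N$ with $\xi$ on its boundary circle. A ray to $\xi$ in the convex hull of the limit set is asymptotic to the boundary plane. This is impossible, since $\tilde N$ contains a uniform neighborhood of that hull.

(b) \emph{If $\lambda\ge1$ on $\mathcal B$, then $\lambda(\xi)>0$.} Otherwise, by (a), $\log\lambda(h)$ is the signed distance from $h$ to a fixed horoball at $\xi$. By convex cocompactness, a ray to $\xi$ stays within bounded distance of the union of the horoballs in $\mathcal B$. So this signed distance is not bounded below, a contradiction.

By (b), each $\lambda$ with $\lambda\ge1$ on $\mathcal B$ satisfies $\lambda(h)\ge c|h|$ on $\mathcal B$ for some $c>0$. Its contact set $\{h\in\mathcal B\mid\lambda(h)=1\}$ is therefore finite, and the corresponding face of the closed convex hull of $\mathcal B$ is the convex hull of this finite set. The radial projections of these faces are convex ideal polyhedra. They meet face to face and cover the interior of $\tilde N$.

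We claim that each $h\in\mathcal B$ lies in finitely many faces. If not, there are functionals $\lambda_k\ge1$ on $\mathcal B$ and distinct $h_k\in\mathcal B$ with $\lambda_k(h)=\lambda_k(h_k)=1$. We may assume that the directions of the $h_k$ converge to a limit point $\xi$. If a subsequence of $(\lambda_k)$ converges, its limit contradicts (b). Otherwise a limit of $\lambda_k/|\lambda_k|$ vanishes at both $h$ and $\xi$, which contradicts (a). Hence there are finitely many polyhedra modulo $\Gamma$, and they decompose $N$. The triangles of $\partial N$ are among their faces, because the dihedral angles are less than $\pi$.

Finally, $\Gamma$ is left-orderable, since $M$ is irreducible with $b_1(M)>0$ \cite{BRW}. It acts freely on the vertices, so they have an invariant total order. As in \cite{Ha}, triangulate each cell by coning from its least vertex, by induction on dimension. This is equivariant, is compatible on common faces, and creates no flat tetrahedra.
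\end{proof}

\subsection{The potential function and its properties}

\begin{lemma}\label{lem:pot}
Let $\alpha_1,\alpha_2,\alpha_3>0$ have sum $\pi$. On the plane $t_1+t_2+t_3=0$, there is $c>0$ such that
\[
\sum_j\Big(\frac\pi2-\alpha_j\Big)|t_j|\ge c|t|
\quad\text{and}\quad
f(t):=\re\sum_j\big(\Lambda(\alpha_j+it_j)-\Lambda(\alpha_j)\big)\ge c\min(|t|^2,|t|).
\]
\end{lemma}

\begin{proof}
The first function is linear on the six sectors cut out by the lines $t_j=0$. At $(1,-1,0)$ it equals $\alpha_3>0$, and similarly on the other five rays. This proves the first inequality. The function $f$ differs from it by a bounded amount, so $f$ is proper.

The derivative of $\re\Lambda(\alpha+it)$ is $\arctan(\cot\alpha\tanh t)$. At a critical point of $f$, the three numbers $\cot\alpha_j\tanh t_j$ therefore have a common value $k$. If some $\alpha_j=\pi/2$, then $k=0$. Otherwise we use the identities
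\[
\sum_j\tanh t_j+\prod_j\tanh t_j=0,\qquad\sum_j\tan\alpha_j=\prod_j\tan\alpha_j .
\]
They give $k+k^3=0$, so again $k=0$. In both cases $t=0$.

The Hessian at $0$ is $\sum_j\cot\alpha_j\,t_j^2$. In the variables $t_1,t_2$ it has determinant $1$ and positive diagonal entries. So $0$ is a non-degenerate minimum and the only critical point, and the second inequality follows.
\end{proof}

\begin{lemma}\label{lem:conv}
The integral \eqref{defZ} converges absolutely, is real, and depends on the angle structure only through its boundary angles.
\end{lemma}

\begin{proof}
By \eqref{Sinfty} and Lemmas \ref{lem:lin} and \ref{lem:pot}, the integrand decays exponentially, locally uniformly in $\alpha$. The substitution $s\mapsto-s$ conjugates it. Two angle structures with the same boundary angles differ by an element of $y(\R^{E^\circ})$. The two integrals are then related by a translation of the contour through angle structures, and Cauchy's theorem applies.
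\end{proof}

\subsection{Asymptotic formula for the partition function}

Let $Y$ be a geometric triangulation of $N$, with dihedral angles $\alpha$. If all edge lengths vary freely, the tetrahedra still fit together, with total angle $\omega_e(\ell)$ at the edge $e$. Let
\[
J=\big(\partial\omega_e/\partial\ell_{e'}\big)_{e,e'\in E^\circ}.
\]
By \eqref{sines}, $J$ is the symmetric matrix with $s^{\top}Js=\frac12\sum_q\cot\alpha_q\,y_q(s)^2$. It is positive definite by Lemma \ref{lem:lin} and the proof of Lemma \ref{lem:pot}.

\begin{proposition}\label{prop:laplace}
The asymptotic formula of Theorem \ref{fixed} holds with
\[
A(N)=(\det J)^{-1/2}\prod_q(2\sin\alpha_q)^{\alpha_q/\pi-1/2}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lin} there is $\dot\alpha\in\mathcal S$ with edge sums $\vartheta$ on $E$ and $0$ on $E^\circ$. We use the angle structure $\alpha+\B^2\dot\alpha$. By Lemma \ref{lem:S}, the logarithm of the factor of a quad is
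\[
-\frac{\Lambda(\alpha_q+i\pi\B y_q)}{\pi\B^2}+\Big(\frac{\alpha_q+\dot\alpha_q}{\pi}-\frac12\Big)\log\big(2\sin(\alpha_q+i\pi\B y_q)\big)+O\big(\B^2(1+\B|y_q|)\big).
\]
We have $\sum_q\Lambda(\alpha_q)=\Vol(N)$. Moreover $\sum_qy_q(s)\log\sin\alpha_q=0$, since the product of the moduli of the shape parameters around each interior edge is one. By \eqref{sines}, $\sum_q\dot\alpha_q\log(2\sin\alpha_q)=\frac12\sum_e\vartheta_e\ell_e$. So the integrand, multiplied by $e^{\Vol(N)/\pi\B^2}$, converges pointwise to
\[
e^{-\pi s^\top Js}\ \exp\Big(\frac1{2\pi}\sum_e\vartheta_e\ell_e\Big)\prod_q(2\sin\alpha_q)^{\alpha_q/\pi-1/2}.
\]
By Lemma \ref{lem:pot}, its modulus is at most $\exp\big(C(1+\B|s|)-c\min(|s|^2,|s|/\B)\big)$. Dominated convergence gives the result.
\end{proof}

\subsection{The 1-loop term and torsion}

\begin{proposition}\label{prop:tor}
The boundary lengths are local coordinates on the space of holonomies and horoballs, and
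\[
\frac{\tau_M\prod_pdh_p}{\prod_{e\in E}d\ell_e}=\frac1{\det J}\ \prod_{T}k_T\prod_{f}k_f^{-1}\prod_{e\in E^\circ}k_e ,
\]
where $T$ runs over the tetrahedra and $f$ over the interior faces of $Y$.
\end{proposition}

\begin{proof}
The cells dual to the tetrahedra, the interior faces and the interior edges form a spine of $M$, with cells of dimension $0$, $1$ and $2$ respectively. To each such simplex $\sigma$ attach the complex
\begin{equation}\label{column}
\g\longrightarrow\bigoplus_{p\in\sigma}T_{h_p}\mathcal H\longrightarrow\bigoplus_{e\subset\sigma}\R ,
\end{equation}
given by the infinitesimal action and the differential of the lengths. Restriction to faces makes these into a complex of coefficient systems on the spine. Equivariant cochains form a double complex, each of whose terms carries a density. We compute its torsion in the two possible orders.

First take the cohomology of \eqref{column}. It is exact for tetrahedra and faces. For an edge, its only cohomology is the line of infinitesimal rotations about the edge. The torsion of \eqref{column} is the number $k_\sigma$ of \eqref{defk}, and it enters with the sign given by the dimension of the dual cell. The total cohomology is $\R^{E^\circ}$, with the rotation angles as coordinates.

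Next take cohomology along the spine. The first term gives $H^1(M;\g)$ with its density $\tau_M$. The second term splits over the vertices. The summand of $p$ is the cochain complex of a spine of the link of $p$, with constant coefficients $T_{h_p}\mathcal H$. The link is a disc, so this summand gives $T_{h_p}\mathcal H$ with density $dh_p$. The third term splits over the edges. The summand of $e$ is the cochain complex of a closed 2-cell if $e$ is interior, and of an arc or a point otherwise. It gives $\R$ with density $d\ell_e$.

Comparing the two computations yields an exact sequence
\[
0\longrightarrow H^1(M;\g)\longrightarrow\R^{E\cup E^\circ}\Big/\bigoplus_pT_{h_p}\mathcal H\longrightarrow\R^{E^\circ}\longrightarrow0 ,
\]
in which $\bigoplus_pT_{h_p}\mathcal H$ injects into $\R^{E\cup E^\circ}$. To identify the maps, lift a variation of the lengths to a variation of the horoballs of each tetrahedron. The discrepancies across faces form a $\g$-valued 1-cochain. Its coboundary at an interior edge $e$ is the rotation by $\pm d\omega_e$. If this vanishes for all $e$, the cochain represents the variation of the holonomy. So the last map is $\pm d\omega$, and the kernel of $d\omega$ in $\R^{E\cup E^\circ}$ is the tangent space to holonomies and horoballs.

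The multiplicativity of torsion \cite{Mi1} now gives
\[
\tau_M\prod_pdh_p\prod_{e\in E^\circ}d\omega_e=\prod_Tk_T\prod_fk_f^{-1}\prod_{e\in E^\circ}k_e\prod_{e\in E\cup E^\circ}d\ell_e .
\]
Since $J$ is invertible, $\ker d\omega$ projects isomorphically to $\R^E$. Dividing by $\prod d\omega_e$ proves the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By Propositions \ref{prop:EP} and \ref{prop:laplace}, it remains to check \eqref{amp}. For one tetrahedron $T$, equation \eqref{sines} and Lemma \ref{lem:k} give
\[
\prod_{q\subset T}(2\sin\alpha_q)^{2\alpha_q/\pi-1}=\frac{R}{a_qa_{q'}a_{q''}}\exp\Big(\sum_{e\subset T}\frac{\alpha_e}\pi\ell_e\Big)
=k_T\exp\Big(\sum_{e\subset T}\Big(\frac{\alpha_e}\pi-1\Big)\ell_e\Big).
\]
Multiply over all $T$. If $d$ tetrahedra meet at $e$, counted with multiplicity, the coefficient of $\ell_e$ in the exponent is $2-d$ for $e\in E^\circ$ and $\theta_e/\pi-d$ for $e\in E$. The number of interior faces at $e$ is $d$ in the first case and $d-1$ in the second. So the product equals
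\[
\exp\Big(\sum_{e\in E}\Big(\frac{\theta_e}\pi-1\Big)\ell_e\Big)\prod_Tk_T\prod_fk_f^{-1}\prod_{e\in E^\circ}k_e ,
\]
and Proposition \ref{prop:tor} completes the proof.
\end{proof}

\section{Asymptotics in the continuum limit}

Fix $X$ and $\eta$. Choose a smooth family $g_x$ of hyperbolic metrics on $\Sigma$, with $x$ in a small closed ball of $\R^{-3\chi(\Sigma)}$, which gives a chart of $\Teich(\Sigma)$ centered at $X$. Let $\T$ be an $(\eta,\delta)$-mesh for $g_0$. Its valence is bounded, and $|E|$ is comparable to $\delta^{-2}$. We always assume that $\delta$ is small. Constants may depend on $X$, $\eta$, the chart, and the filling when one is present, but not on $\T$ or $\delta$.

\subsection{Deformations of the mesh}

Let $W$ be the space of vectors $w=(x,(v_p)_{p\in P})$ with $v_p\in T_p\Sigma$. A small $w$ describes the metric $g_x$ together with the points $\exp_p(v_p)$, where the exponential map is that of $g_0$. For an edge $e$, put
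\[
|w|_e^2=|x|^2+\sum_p|v_p|^2+\delta^{-2}\sum_{pp'}|v_p-v_{p'}|^2,\qquad\|w\|^2=\sum_{e\in E}|w|_e^2 .
\]
The sums in $|w|_e$ run over the vertices and edges of the two triangles at $e$, and differences are taken by parallel transport. Note that
\begin{equation}\label{norms}
|x|\le C\delta\|w\|,\qquad\sum_e|w|_e\le C\delta^{-1}\|w\| .
\end{equation}

We say that a family of functions $f_e(w)$ has \emph{size $\varepsilon$} if $f_e$ depends only on the variables occurring in $|w|_e$, and if $f_e$ and its first three derivatives with respect to this norm are $O(\varepsilon)$ on a ball $|w|_e\le c$. We use the following remark. Suppose that a smooth function $f(x,p,p')$ vanishes to order $k$ on the diagonal $p=p'$. In local coordinates, $\delta^{-k}f(x,p,p+\delta\xi)$ is smooth in $(x,p,\xi,\delta)$, also at $\delta=0$. Hence the values of $f$ at the displaced endpoints of the edges have size $\delta^k$.

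Let $d_e(w)$ be the length of $e$ in the deformed triangulation, and put
\[
\ell^F_e(w)=2\log\sinh(d_e(w)/2).
\]
Let $\theta^F_e(w)$ be the angles defined as in Section \ref{sub:bc}. These are the boundary lengths and dihedral angles of the union $N_F(w)$ of ideal prisms, for the horoballs assigned by $g_x$. Applying the remark to the squared distance, we see that $\ell_e^F-2\log\delta$ and $\theta^F_e$ have size $1$. Let
\[
\dot\ell:W\to\R^E\qquad\text{and}\qquad L:W\to\R^E_0
\]
be the differentials of $\ell^F$ and $\theta^F$ at $0$. The map $L$ takes values in $\R^E_0$ because $\sum_{e\ni p}(\pi-\theta_e^F)=2\pi$ at every vertex. Define also
\[
K:W\oplus\R^P\to\R^E,\qquad K(w,u)_{pp'}=\dot\ell_{pp'}(w)+u_p+u_{p'} .
\]
The spaces $\R^P$ and $\R^E$ carry their standard Euclidean norms.

\begin{lemma}\label{lem:korn}
For a triangle $f$, let $\operatorname{osc}_f(w)$ be the oscillation of $\dot\ell(w)$ on its three edges. Then $\|w\|^2\le C\sum_f\operatorname{osc}_f(w)^2$.
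\end{lemma}

\begin{proof}
Extend each $v_p$ by radial parallel transport, and interpolate with the barycentric coordinates of the hyperboloid model. This gives a Lipschitz vector field $v$ on $\Sigma$. The triangles have bounded shape, so $\|v\|_{H^1}^2+|x|^2$ is comparable to $\delta^2\|w\|^2$.

Let $\dot g=\dot g_x+\mathcal L_vg_0$, where $\dot g_x$ is the derivative of the family of metrics in the direction $x$. The conformal Killing operator is elliptic, and it has no kernel in genus at least two. The traceless parts of the $\dot g_x$ span a complement of its range. Hence the traceless part $\dot g^\circ$ satisfies
\[
\|v\|_{H^1}^2+|x|^2\le C\|\dot g^\circ\|_{L^2}^2 .
\]

Let $f$ be a triangle with an edge $e$, and use normal coordinates at a point of $f$. Up to $O(\delta|w|_e)$, the tensor $\dot g$ is constant on $f$, and its values on the three unit edge directions are the three values of $\dot\ell(w)$. These directions are uniformly separated, so $|\dot g^\circ|\le C(\operatorname{osc}_f(w)+\delta|w|_e)$ on $f$. Squaring and integrating gives
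\[
\|w\|^2\le C\sum_f\operatorname{osc}_f(w)^2+C\delta^2\|w\|^2 .
\]
The last term can be absorbed when $\delta$ is small.
\end{proof}

\begin{proposition}\label{prop:inv}
The maps $L$ and $K$ are isomorphisms. Their norms and the norms of their inverses are bounded independently of $\T$.
\end{proposition}

\begin{proof}
Both maps are bounded, since their components are differentials of functions of size $1$. For a Euclidean triangle with sides $e^{\ell_j/2}$ and opposite angles $\psi_j$, the law of sines gives
\[
\sum_j\dot\ell_j\dot\psi_j=2\sum_j\cot\psi_j\,\dot\psi_j^2 .
\]
If the angles are bounded below, this is at least a constant times the squared oscillation of $\dot\ell$. For a triangle of $\T$, the numbers $\psi$ of Section \ref{sub:bc}, as functions of $\ell^F$, differ from these Euclidean angles by $O(\delta^2)$ in the $C^1$ norm. Summing over triangles and using Lemma \ref{lem:korn}, we get
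\begin{equation}\label{coercive}
\langle\dot\ell(w),Lw\rangle\ge c\|w\|^2 .
\end{equation}
Thus $|Lw|\ge c\|w\|$.

The vector $(u_p+u_{p'})$ is orthogonal to $\R^E_0$, so $\langle K(w,u),Lw\rangle$ equals the left side of \eqref{coercive}. Hence $\|w\|\le C|K(w,u)|$. It follows that $|(u_p+u_{p'})|\le C|K(w,u)|$. The three sums on a triangle determine $u$ at its vertices, so $|u|\le C|K(w,u)|$. Finally $|E|=3|P|-3\chi(\Sigma)$, so the source and target of each map have the same dimension.
\end{proof}

\subsection{Existence of ideal polyhedral structures}

Now fix a filling $M$. The conformal boundary $g_x$ carries a projective structure. Let $\phi$ be its developing map, written in a Fuchsian coordinate $z$, and let $\mathsf q_x$ be the Schwarzian derivative of $\phi$. It depends smoothly on $x$, and we write $\mathsf q=\mathsf q_0$. For nearby points put
\[
\beta(z,z')=\log\frac{(\phi(z)-\phi(z'))^2}{\phi'(z)\phi'(z')(z-z')^2}=-\frac16\,\mathsf q_x(z)(z-z')^2+O(|z-z'|^3).
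\]
This function is symmetric and is invariant under M\"obius changes of both $z$ and $\phi$. It is therefore well defined near the diagonal of $\Sigma\times\Sigma$. Let $\beta_e(w)$ be its value at the displaced endpoints of $e$. It has size $\delta^2$.

Consider the ideal triangles of $M_{g_x}$ spanned by the displaced vertices, with the horoballs assigned by $g_x$. Let $ijk$ and $jil$ be the positively oriented triangles at $e=ij$. The distance between horoballs of diameters $d,d'$ at $p,p'\in\C$ is $\log(|p-p'|^2/dd')$. The dihedral angle at $e$ is the argument of $\frac{(p_j-p_k)(p_i-p_l)}{(p_i-p_k)(p_j-p_l)}$. So the lengths and dihedral angles are
\begin{equation}\label{ellM}
\ell^M_e=\ell^F_e+\re\beta_e,\qquad\theta^M_e=\theta^F_e+(\Delta\beta)_e,
\end{equation}
where
\[
(\Delta\beta)_e=\tfrac12\im(\beta_{jk}-\beta_{ik})+\tfrac12\im(\beta_{il}-\beta_{jl}).
\]
The sum of $\Delta\beta$ around a vertex telescopes, so $\Delta\beta\in\R^E_0$.

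We isolate the part of $\beta$ that is linear in $\mathsf q$. For any holomorphic quadratic differential $\mathsf q$ on $X$, put
\[
\beta^{\mathsf q}_e(w)=-\tfrac16\mathsf q(\xi,\xi),\qquad w_{\mathsf q}=-L^{-1}\Delta\beta^{\mathsf q}(0).
\]
Here $\xi$ is the velocity at the midpoint of the $g_0$-geodesic, parametrized by $[0,1]$, which joins the displaced endpoints of $e$. Both expressions are real linear in $\mathsf q$ and are defined without reference to $M$. By Proposition \ref{prop:inv}, $\|w_{\mathsf q}\|\le C\delta\|\mathsf q\|$. When $\mathsf q$ is the Schwarzian of $M_X$,
\begin{equation}\label{betalin}
\beta_e-\beta_e^{\mathsf q}=(\text{a function of size }\delta^3)+(\text{a function of size }\delta^2\text{ vanishing for }x=0).
\end{equation}

\begin{proposition}\label{prop:exist}
There is $w_*=(x_*,v_*)$ with $\theta^M(w_*)=\theta$ and
\[
\|w_*\|\le C\delta,\qquad|x_*|\le C\delta^2,\qquad\|w_*-w_{\mathsf q}\|\le C\delta^2 .
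\]
The corresponding ideal triangles bound an ideal polyhedral structure $N$ on $(M,\T)$.
\end{proposition}

\begin{proof}
The map $F=\theta^M-\theta$ takes values in $\R^E_0$. The size estimates give
\[
|F(0)|\le C\delta,\qquad\|dF_w-L\|\le C(\|w\|+\delta^2).
\]
By Proposition \ref{prop:inv}, the map $w\mapsto w-L^{-1}F(w)$ is a contraction of a ball of radius $O(\delta)$. Let $w_*$ be its fixed point. The bound on $x_*$ follows from \eqref{norms}. We have $|Lw_*+F(0)|\le C\delta^2$, and \eqref{betalin} gives $|F(0)-\Delta\beta^{\mathsf q}(0)|\le C\delta^2$. This proves the last estimate.

It remains to check that the ideal triangles form an embedded surface. Use upper half-space coordinates $(z,t)$ over a projective chart. The Euclidean triangles on the displaced vertices triangulate a region of the chart. Over each of them, the ideal triangle is given by $t^2=R^2-|z-z_0|^2$, where $z_0$ is the circumcenter and $R=O(\delta)$ is the circumradius. So in the coordinates $(z,t^2)$, the surface is the graph of a function with values $O(\delta^2)$ and Lipschitz constant $O(\delta)$.

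The point of the Epstein surface $S_r$ over $p$ satisfies
\[
z=p+O(e^{-2r}),\qquad t^2=4e^{-2r}\varrho(p)^{-2}+O(e^{-4r}),
\]
and both are smooth functions of $(p,e^{-2r})$. This change of coordinates is a diffeomorphism up to the boundary. Hence the surface is a graph over $\Sigma$, minus the vertices, inside the end $\Sigma\times[r_0,\infty)$. The region $N$ below it is homeomorphic to $M\smallsetminus P$ and contains $N_{r_0}$. Its dihedral angles are the $\theta_e<\pi$, so it is convex.
\end{proof}

\subsection{The volume}

\begin{proposition}\label{prop:vol}
$\Vol(N)-\frac12\Vol(N_F)=V_R(M,X)+O(\delta^2)$.
\end{proposition}

\begin{proof}
Fix the metric and the points given by $w_*$. For $0\le t\le1$, consider the projective structure with Schwarzian $t\mathsf q_{x_*}$. We can choose $r_0$ uniformly in $t$. As in the proof of Proposition \ref{prop:exist}, the ideal triangles form a graph in the hyperbolic end of this structure. Let $U_t$ be the region between $S_{r_0}$ and this graph, and put
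\[
\mathcal G(t)=\Vol(U_t)+\frac14\int_{S_{r_0}}H\,da-\pi r_0\chi(\Sigma).
\]
By the definition of renormalized volume,
\[
\mathcal G(1)=\Vol(N)-V_R(M,g_{x_*}),\qquad\mathcal G(0)=\tfrac12\Vol(N_F(w_*)).
\]

The surface $S_{r_0}$ is the inner boundary of $U_t$, so by Lemma \ref{lem:W} its contribution to $\mathcal G'$ cancels. Thus $\mathcal G'=-\frac12\sum_e\ell_e\dot\theta_e$. By \eqref{ellM}, along this path $\ell_e=\ell^F_e(w_*)+O(\delta^2)$ and $\dot\theta_e=O(\delta^2)$. There are $O(\delta^{-2})$ edges, so
\[
\mathcal G(1)-\mathcal G(0)=-\tfrac12\big\langle\ell^F(w_*),\,\theta-\theta^F(w_*)\big\rangle+O(\delta^2).
\]

Now apply the Schl\"afli formula to $N_F(w)$ along the segment from $w_*$ to $0$. It gives
\[
\tfrac12\Vol(N_F)-\tfrac12\Vol(N_F(w_*))=-\tfrac12\big\langle\ell^F(w_*),\,\theta-\theta^F(w_*)\big\rangle+O(\|w_*\|^2).
\]
Subtracting, we get $\mathcal G(1)=\frac12\Vol(N_F)+O(\delta^2)$. Since $V_R$ is smooth and $|x_*|\le C\delta^2$, the result follows.
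\end{proof}

\subsection{The 1-loop term}

Put
\[
\lambda(\mathsf q)=\dot\ell(w_{\mathsf q})+\re\beta^{\mathsf q}(0)\in\R^E,\qquad
\epsilon_e=|w_*-w_{\mathsf q}|_e+|w_*|_e^2+\delta^3 .
\]
By Proposition \ref{prop:exist}, $|\epsilon|=O(\delta^2)$, and hence $\sum_e\epsilon_e=O(\delta)$. Taylor's formula and \eqref{betalin} give
\begin{equation}\label{elldiff}
\ell^M_e(w_*)-\ell^F_e(0)=\lambda_e(\mathsf q)+O(\epsilon_e).
\end{equation}

\begin{proposition}\label{prop:loop}
There is a real linear functional $\Xi_\T$ on the holomorphic quadratic differentials of $X$, which does not depend on $M$ and has norm bounded independently of $\T$, such that
\[
\log\frac{A(N)^2}{A(N_F)}=\log\Tor(M,X)+\Xi_\T(\mathsf q)+O(\delta).
\]
\end{proposition}

\begin{proof}
We use $(w,u)\in W\oplus\R^P$ as coordinates on the space of holonomies and horoballs. The horoball at a displaced vertex is the one assigned by $e^{2u_p}g_x$. Let $\rho_p(w)$ be the density of the area form of $g_x$ in the coordinate $v_p$. Then $\log\rho_p$ has size $1$ and vanishes at $0$, and
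\[
dh_p=\kappa\,e^{2u_p}\rho_p\,dv_p\,du_p
\]
for a universal constant $\kappa$. Let $K^M$ be the differential of $(w,u)\mapsto(\ell^M_{pp'}(w)+u_p+u_{p'})$ at $(w_*,0)$. By Theorem \ref{fixed},
\begin{equation}\label{AM}
A(N)^2=\frac{\kappa^{|P|}\,\tau_M(x_*)}{|\det K^M|}\ \prod_p\rho_p(w_*)\ \exp\Big(\sum_e\Big(\frac{\theta_e}\pi-1\Big)\ell_e^M(w_*)\Big).
\end{equation}

We will use the following consequence of Proposition \ref{prop:inv}. Let $D:W\oplus\R^P\to\R^E$ be linear, with rows $D_e$ such that $\sum_e\|D_e\|^2$ is small. The Hilbert--Schmidt norm of $K^{-1}D$ is then small, so
\begin{equation}\label{det}
\log\Big|\frac{\det(K+D)}{\det K}\Big|=\tr(K^{-1}D)+O\Big(\sum_e\|D_e\|^2\Big),\qquad|\tr(K^{-1}D)|\le C\sum_e\|D_e\| .
\end{equation}

For $\Sigma\times I$ we have two sets of coordinates $(w_\pm,u_\pm)$. The corresponding functions $\beta_e$ have size $\delta^2$ and vanish when $x_+=x_-$. Their differentials at $0$ therefore involve only $x_\pm$, and they have norm $O(\delta^3)$ by \eqref{norms}. By the analogue of \eqref{det} for $K\oplus K$, the Jacobian of the boundary lengths is $|\det K|^2(1+O(\delta))$. Thus
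\begin{equation}\label{AF}
A(N_F)=\frac{\kappa^{|P|}\sqrt{\tau_{\Sigma\times I}}}{|\det K|}\ \exp\Big(\sum_e\Big(\frac{\theta_e}\pi-1\Big)\ell_e^F(0)\Big)\,(1+O(\delta)).
\end{equation}

We compare \eqref{AM} and \eqref{AF} factor by factor. The torsions contribute $\log\Tor(M,X)+O(\delta^2)$. By \eqref{elldiff}, the exponentials contribute
\[
\Xi_1(\mathsf q)+O(\delta),\qquad\Xi_1(\mathsf q)=\sum_e\Big(\frac{\theta_e}\pi-1\Big)\lambda_e(\mathsf q).
\]
In the same way, the area densities contribute
\[
\Xi_2(\mathsf q)+O(\delta),\qquad\Xi_2(\mathsf q)=\sum_p(d\log\rho_p)_0(w_{\mathsf q}).
\]

For the determinant, let $D^{\mathsf q}$ be the map with rows
\[
D^{\mathsf q}_e=(d^2\ell_e^F)_0(w_{\mathsf q},\,\cdot\,)+\re\,(d\beta_e^{\mathsf q})_0 .
\]
It is linear in $\mathsf q$, and $\|D^{\mathsf q}_e\|\le C(|w_{\mathsf q}|_e+\delta^2\|\mathsf q\|)$. The differential at $w_*$ of the second term of \eqref{betalin} has norm $O(\delta^3)$, by \eqref{norms} and the bound on $x_*$. Taylor's formula therefore shows that the row $e$ of $K^M-K-D^{\mathsf q}$ has norm $O(\epsilon_e)$. By \eqref{det}, the determinants contribute
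\[
\Xi_3(\mathsf q)+O(\delta),\qquad\Xi_3(\mathsf q)=-\tr(K^{-1}D^{\mathsf q}).
\]

Each $\Xi_j$ is linear and is defined without reference to $M$. Each is bounded by
\[
C\sum_e\big(|w_{\mathsf q}|_e+\delta^2\|\mathsf q\|\big)\le C\|\mathsf q\| .
\]
So we can take $\Xi_\T=\Xi_1+\Xi_2+\Xi_3$.
\end{proof}

\subsection{Correction of the boundary angles}

Let $\mu_x$ be the Beltrami differential of $\dot g_x$. The real bilinear form $\re\int_X\mathsf q\,\mu_x$ is the usual perfect pairing between quadratic differentials and $T_X\Teich(\Sigma)$. Here the integral is taken with Lebesgue measure in conformal coordinates.

\begin{lemma}\label{lem:pair}
We have
\[
\big\langle L(x,0),\lambda(\mathsf q)\big\rangle=-2\re\int_X\mathsf q\,\mu_x+O\big(\delta\,|x|\,\|\mathsf q\|\big).
\]
\end{lemma}

\begin{proof}
By the Schl\"afli formula, the form $\sum_e\ell_e^Fd\theta_e^F$ is closed. So $\langle Lw,\dot\ell(w')\rangle$ is symmetric in $w$ and $w'$. With $w=(x,0)$ and $\beta=\beta^{\mathsf q}(0)$, the left side of the lemma equals
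\[
\langle Lw,\re\beta\rangle-\langle\dot\ell(w),\Delta\beta\rangle .
\]
This is a sum over triangles.

Consider one triangle in a conformal coordinate, with positively oriented side vectors $e_1,e_2,e_3$, so that $e_1+e_2+e_3=0$. Up to a relative error $O(\delta)$, we may treat it as Euclidean, with $\mathsf q$ and $\mu=\mu_x$ constant. Then $\beta_j=-\mathsf q e_j^2/6$. The variations of the lengths and angles are
\[
\dot\ell_j=\re\zeta_j,\qquad\dot\psi_3=\tfrac12\im(\zeta_1-\zeta_2)\quad\text{and cyclically},
\]
where $\zeta_j=c+2\mu\,\bar e_j/e_j$ and $c$ does not depend on $j$. The contribution of the triangle is
\[
\frac12\sum_{\rm cyc}\big(\im(\zeta_1-\zeta_2)\re\beta_3-\re\zeta_3\im(\beta_1-\beta_2)\big)=-\frac12\im\sum_{\rm cyc}\zeta_3(\beta_1-\beta_2).
\]
Now $\beta_1-\beta_2=\mathsf q\,e_3(e_1-e_2)/6$, and $\sum_{\rm cyc}\bar e_3(e_1-e_2)=12i\,\mathrm{Area}$. So the contribution is $-2\re(\mathsf q\mu)\,\mathrm{Area}$, whatever the shape of the triangle. Summing over the triangles proves the lemma.
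\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:pair}, the pairing $\langle L(x,0),\lambda(\mathsf q)\rangle$ is uniformly non-degenerate for small $\delta$. So there is a unique vector $x_\T$ such that
\begin{equation}\label{counter}
\big\langle L(x_\T,0),\lambda(\mathsf q)\big\rangle=-\pi\,\Xi_\T(\mathsf q)\qquad\text{for all }\mathsf q,
\end{equation}
and $|x_\T|\le C$. Put $\vartheta=L(x_\T,0)$. This vector lies in $\R^E_0$, has bounded entries, and does not depend on a filling.

Let $M$ be a filling, with Schwarzian $\mathsf q$ at $X$. Statement (1) follows from Propositions \ref{prop:exist} and \ref{prop:EP}. Apply Theorem \ref{fixed} to $N$ and to the components of $N_F$, recalling that $N_F$ has two copies of $\Sigma$ in its boundary. This gives (2), with
\[
\mathcal V=\Vol(N)-\tfrac12\Vol(N_F),\qquad
\mathcal A=\frac{A(N)}{\sqrt{A(N_F)}}\exp\Big(\frac1{2\pi}\big\langle\vartheta,\ell^M(w_*)-\ell^F(0)\big\rangle\Big).
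\]

The estimate for $\mathcal V$ is Proposition \ref{prop:vol}. Since $|\vartheta|=O(\delta^{-1})$ and $|\epsilon|=O(\delta^2)$, equations \eqref{elldiff} and \eqref{counter} give
\[
\big\langle\vartheta,\ell^M(w_*)-\ell^F(0)\big\rangle=-\pi\,\Xi_\T(\mathsf q)+O(\delta).
\]
Together with Proposition \ref{prop:loop}, this shows that $2\log\mathcal A=\log\Tor(M,X)+O(\delta)$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{fixed} with $\vartheta=0$, the inner limit is $-\Vol(N)+\frac12\Vol(N_F)$. Proposition \ref{prop:vol} gives the outer limit.
\end{proof}

\end{document}
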